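\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dl}{\partial}
\newcommand{\ra}{\longrightarrow}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}

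\begin{document}
\title[Descent of K-Stability]{Descent of K-Stability and the Generalized Futaki Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32Q20; Secondary: 14J45, 14D06}
\keywords{Futaki invariant, K-stability, Mabuchi energy, Fano manifold, logarithmic forms.}

\begin{abstract}
Let $Y$ be a Fano manifold and let $X\sim_{\mathbb Q}-cK_Y$ be a smooth divisor with $\frac12\le c<1$. We show that every special degeneration of $X$ extends to a special degeneration of $Y$ with proportional generalized Futaki invariant. Hence K-semistability and K-stability pass from $Y$ to every such $X$, and so do a lower bound for the K-energy and its properness. The theorem has a version in every codimension. For arbitrary $0<c<1$ we prove that the greatest Ricci lower bound of $X$ exceeds half that of $Y$.
\end{abstract}
\maketitle

\section{Introduction}
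\subsection{Statement of results}
We consider complex projective manifolds $X\subset Y$ which are related in the following way.
\smallskip
\begin{enumerate}
\item $Y$ has dimension $m$, and $-K_Y=kH$ for an ample line bundle $H$.
\item $D_j=\{f_j=0\}\in|d_jH|$, $1\le j\le r$, are smooth divisors whose sum $D$ has simple normal crossings.
\item $X=D_1\cap\dots\cap D_r$ has dimension $n=m-r\ge1$, and $\iota:=k-\sum d_j$ is positive. Thus $X$ is a Fano manifold with $-K_X=\iota H$.
\item $\iota\le d_j$ for every $j$.
\end{enumerate}
\smallskip

When $r=1$ these conditions say exactly that $Y$ is Fano and that $X$ is a smooth divisor with
\begin{align*}
X\sim_{\mathbb Q}-cK_Y\ ,\qquad \tfrac12\le c<1\ .
\end{align*}
When all $d_j$ are equal, (2) is no restriction on a smooth complete intersection: by Bertini's theorem it holds for a general basis of the span of the equations.

Let $M$ be a Fano manifold with $-K_M=eH$. A test configuration $\bM\rightarrow\mathbb A^1$ of $M$ is \emph{special} if its central fiber $M_0$ is a klt Fano variety. The order of vanishing along $M_0$ restricts to an integer valued valuation $v$ on $M$. Let $A(v)$ be its log discrepancy. We evaluate $v$ on sections of $\ell H$ by trivializing $H$ near the center of $v$. This filters $H^0(M,\ell H)$, and we let $W(\ell)$ be the sum of the jumping numbers, counted with multiplicity.

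\begin{definition}\emph{(\cite{Don}, \cite{Fuj1}, \cite{Li1})}
The number $S(v)$ and the generalized Futaki invariant $F_1(\bM)$ are the first two coefficients in
\begin{align*}
\frac{W(\ell)}{\ell\,h^0(M,\ell H)}=S(v)+F_1(\bM)\frac1\ell+\dots\ .
\end{align*}
They are related by
\begin{align}\label{beta}
-2F_1(\bM)=A(v)-eS(v)\ .
\end{align}
\end{definition}
Here $\ell$ is large and divisible. As in \cite{PT}, the stable sign of $F_1$ is the negative one.

Our first result says that degenerations of $X$ are induced by degenerations of $Y$.

\begin{theorem}\label{extension}
Assume \emph{(1)--(4)}. After a finite base change, every nontrivial special test configuration $\bX$ of $X$ is the intersection of the closures of the $D_j$ in a nontrivial special test configuration $\bY$ of $Y$ such that
\begin{align}\label{futaki}
F_1(\bY)=\frac{k(n+1)}{\iota(m+1)}\,F_1(\bX)\ .
\end{align}
\end{theorem}

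The number $S(v)$ makes sense for every divisorial valuation. The \emph{stability threshold} $\delta(M)$ is the infimum of $A(v)/eS(v)$ over all of them (\cite{FO}, \cite{BJ}). We rely on the following known facts.

\medskip
\noindent\textbf{Theorem} (\emph{Criteria for stability of a Fano manifold $M$})

\smallskip
\noindent i) (\cite{LX}) \emph{$M$ is K-semistable (K-stable) if and only if $F_1\le0$ ($F_1<0$) for all nontrivial special test configurations. If $M$ is K-polystable, those with $F_1=0$ are products.}

\smallskip
\noindent ii) (\cite{Tian97}, \cite{Ber}, \cite{CDS}, \cite{Tian15}, \cite{Li2}) \emph{$M$ is K\"ahler Einstein if and only if it is K-polystable. The K-energy in $c_1(M)$ is bounded from below (proper) if and only if $M$ is K-semistable (K-stable).}

\smallskip
\noindent iii) (\cite{BLZ}, \cite[Theorem 1.2]{LXZ}) \emph{If $\delta(M)\le1$, there is a nontrivial special test configuration with $A(v)/eS(v)=\delta(M)=\delta(M_0)$. We call it optimal.}

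\smallskip
\noindent iv) (\cite{LWX}) \emph{If $M$ is K-semistable, it has a special test configuration with $F_1=0$ whose central fiber is K-polystable.}

\medskip
Combining these with (\ref{futaki}) gives the principal result.

\begin{corollary}\label{descent}\emph{(Descent of K-stability)}
Assume \emph{(1)--(4)}. If $Y$ is K-semistable (K-stable), then so is $X$. Equivalently, if the K-energy of $Y$ is bounded from below (proper), then so is the K-energy of $X$. Moreover, whenever $\delta(X)\le1$,
\begin{align}\label{delta}
(n+1)\Big(\frac1{\delta(X)}-1\Big)\le(m+1)\Big(\frac1{\delta(Y)}-1\Big)\ .
\end{align}
\end{corollary}

When $Y$ has vector fields, what remains is a question of finite dimensional invariant theory. Let $\Gamma$ be the group of automorphisms of $(Y,H)$ which preserve a fixed isomorphism $-K_Y\cong kH$. It is a finite extension of $\Aut(Y)$.

\begin{corollary}\label{poly}
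Assume \emph{(1)--(4)}, and let $Y$ be K\"ahler Einstein. If the $\Gamma$ orbit of $(f_1,\dots,f_r)$ in $\bigoplus H^0(Y,d_jH)$ is closed, then $X$ is K\"ahler Einstein.
\end{corollary}

\begin{corollary}\label{homog}
Let $Y$ be a rational homogeneous manifold with $-K_Y=kH$, and suppose $0<k-rd\le d$. Then every smooth positive dimensional complete intersection of $r$ members of $|dH|$ is K-semistable. If none of them has a nontrivial $\C^*$ action, then all of them are K-stable.
\end{corollary}

Without (4), stability need not descend. A smooth hyperplane section of $Gr(2,5)$, for which $c=\frac15$, is not K-semistable \cite{Fuj2}. Nevertheless the loss is uniformly bounded. Recall that $\min\{\delta,1\}$ is the greatest Ricci lower bound \cite{BBJ}.

\begin{theorem}\label{half}
Let $Y$ be a Fano manifold of dimension at least two, and let $X\sim_{\mathbb Q}-cK_Y$ be a smooth divisor with $0<c<1$. Then
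\begin{align*}
\min\{\delta(X),1\}>\tfrac12\min\{\delta(Y),1\}\ .
\end{align*}
\end{theorem}

\begin{example}\label{blowup}
Let $V$ be a K-stable Fano manifold of any dimension with $-K_V=2L$. Let $Z=\{s_0=s_1=0\}$ be a smooth complete intersection of two members of $|L|$. Then the blow up of $V$ along $Z$ is K\"ahler Einstein. Indeed, it is the half anticanonical divisor $\{t_0s_0+t_1s_1=0\}$ in $\PP^1\times V$. The identity component of $\Gamma$ is $SL(2,\C)$, and a tensor of rank two has closed orbit. So Corollary \ref{poly} applies.
\end{example}

\begin{example}
Corollary \ref{homog} gives K-semistability of all smooth linear sections of index one of Grassmannians, spinor varieties and the other homogeneous spaces. It gives K-stability of every smooth intersection of three divisors of type $(1,1)$ in $\PP^3\times\PP^3$, and of two in $\PP^2\times Q^3$, because these threefolds have finite automorphism groups \cite{CPS}. By \cite{Ben}, it also gives K-stability of the smooth Fano complete intersections of type $(d,\dots,d)$ and index at most $d$ in projective space, other than quadrics.
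\end{example}

\begin{remark}
Nothing is assumed about the Picard group of $Y$, and $X$ need be neither general nor symmetric. On the other hand, we do not settle the conjecture that all smooth Fano complete intersections in projective space are K-polystable (see \cite{CDG}). We do not know whether the constant $\frac12$ in the hypothesis $c\ge\frac12$ is optimal.
\end{remark}

\subsection{Background and Motivation}
A Fano manifold is K\"ahler Einstein when its K-energy attains a minimum. The generalized Futaki invariant turns this into an algebraic condition, but the condition involves all degenerations in all projective embeddings. It is therefore hard to check even on familiar manifolds, and one wants operations which preserve it. Taking a smooth ample divisor is the most common way to make a new Fano manifold from an old one. The following developments bear on it.

\medskip
\noindent i) 1991. Tian and Yau \cite{TY} construct complete Ricci flat metrics on $Y\setminus X$ for $X\sim_{\mathbb Q}-cK_Y$, $c<1$. They must assume that $X$ is K\"ahler Einstein. For $c\ge\frac12$, Corollary \ref{descent} supplies this assumption whenever $Y$ is K-stable.

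\smallskip
\noindent ii) 2006. Following \cite{DT}, \cite{Tian97} and \cite{Don}, Paul and Tian \cite{PT} identify $F_1$ with the slope of the reduced K-energy along an arbitrary one parameter subgroup. Arezzo, Ghigi and Pirola \cite{AGP} transfer K\"ahler Einstein metrics along Galois coverings.

\smallskip
\noindent iii) 2014--2019. Li and Xu \cite{LX} reduce K-stability to special test configurations. Fujita \cite{Fuj1} and Li \cite{Li1} express it through valuations.

\smallskip
\noindent iv) 2019--2022. K-stability is proved for all smooth hypersurfaces of index one \cite{Fuj3}, cubic threefolds \cite{LiuXu} and fourfolds \cite{Liu}, and complete intersections of index one with $n\ge10r$ \cite{Zhu}.

\smallskip
\noindent v) 2022--2023. Abban and Zhuang \cite{AZ1}, \cite{AZ2} use inversion of adjunction to bound the stability threshold of a variety from below by thresholds on its subvarieties. They treat hypersurfaces of index two, and those of index $\iota\ge3$ with $n\ge\iota^3$.

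\smallskip
\noindent vi) 2026. Campo, DeVleming and Duarte Guerreiro \cite{CDG} treat the general complete intersection in projective space. See also \cite{Hu}, \cite{LX26} and the problem list \cite{XZ}.

\medskip
The work closest to ours is v). Inequality (\ref{delta}) runs in the opposite direction, from the ambient manifold to the subvariety.

The idea is as follows, for $r=1$. A degeneration of $X$ always extends to $Y$ if the equation $f$ is given a large weight $T$. The central fiber is then a cone over $X_0$, and the extension carries little information. So we decrease $T$. This is possible as long as the central fiber is a cone. The obstruction to being a cone is a class in the first cohomology of a sheaf of logarithmic vector fields. Condition (4) turns it into a class of logarithmic \emph{forms}, and forms can be pulled back along birational maps. This shows that the obstruction vanishes on the central fiber until $T$ reaches exactly the value at which (\ref{futaki}) holds.

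\begin{remark}
Several ingredients are classical. Turning vector fields into forms by means of a volume form is familiar from the Tian--Todorov theorem. Lemma \ref{blow} is a special case of the birational invariance of logarithmic forms, due to Deligne and to Esnault and Viehweg (see \cite{EV}). Lemma \ref{fields} b) is an algebraic relative of the Lichnerowicz obstruction \cite{GMSY}. Formula (\ref{AS}) is the computation which underlies \cite{AZ1}.
\end{remark}

\section{Algebraic degenerations}
In this section we assume only (1)--(3).

\subsection{Rees algebras}
Let $M$ be a Fano manifold with $-K_M=eH$, and put $R_M=\bigoplus_{\ell\ge0}H^0(M,\ell H)$. Away from its vertex the cone $\Spec R_M$ has a nowhere vanishing volume form of degree $e$. Locally
\begin{align}\label{volform}
\Omega_M=s^e\,\eta\wedge\frac{ds}{s}\ ,
\end{align}
where $s$ generates $H$ and $\eta$ is the generator of $K_M$ dual to $s^e$.

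Let $v$ be a nontrivial integer valued valuation on $M$ for which $\gr_vR_M$ is finitely generated. Put
\begin{align*}
\cR_v=\bigoplus_{\ell\ge0,\ \mu\in\mathbb Z}\tau^{-\mu}\{s\in H^0(M,\ell H):v(s)\ge\mu\}\ ,\qquad \bM=\Proj\cR_v\ .
\end{align*}
We call $\ell$ the \emph{degree} and $\mu$ the \emph{weight}. So $\tau$ has degree $0$ and weight $-1$, and $\cR_v/(\tau)=\gr_vR_M$. The scheme $\bM$ is a test configuration with integral central fiber. Every nontrivial special test configuration arises in this way (see \cite{BHJ}, \cite{Fuj1}). Note here that a graded domain is finitely generated as soon as one of its Veronese subrings is.

\begin{lemma}\label{rees}
\emph{a)} Over the smooth locus of $\bM$ the sheaf $\bH=\cO(1)$ is invertible, and $\Spec\cR_v$ minus its line of vertices is the associated $\C^*$ bundle.

\emph{b)} The form $\tau^{-A(v)}\Omega_M\wedge d\tau$ is regular and nowhere zero on the smooth locus of $\Spec\cR_v$.

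\emph{c)} $\bM$ is special if and only if $\Spec\gr_vR_M$ is normal and klt. In that case this cone is Gorenstein with rational singularities, and it has a volume form of degree $e$ and weight $A(v)$.
\end{lemma}
\begin{proof}
The ring $\cR_v$ is normal, because $\cR_v[\tau^{-1}]$ is normal and $\tau$ is prime. The domain $\gr_vR_M$ is nonzero in all large degrees. Hence the $\C^*$ action given by the degree is free at the generic point of $\{\tau=0\}$, and so it is free in codimension one. For $s$ homogeneous of positive degree, the cyclic covering $\{s=1\}\rightarrow\{s\neq0\}\subset\bM$ is therefore \'etale in codimension one. By purity it is \'etale over the smooth locus. This gives a).

For b) we need only the order of $\Omega_M\wedge d\tau$ along $\{\tau=0\}$. Use (\ref{volform}) at the center of $v$. Then $s$ has order zero, and $\eta\wedge d\tau$ has order $A(v)$ along $M_0$ by \cite[Proposition 4.11]{BHJ}.

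For $q$ divisible, the Veronese subring $\cR_v^{(q)}/(\tau)$ is a section ring of $M_0$. By \cite[Lemma 3.1]{Kol} and inversion of adjunction, $\bM$ is special if and only if $(\Spec\cR_v^{(q)},\{\tau=0\})$ is plt. The covering $\Spec\cR_v\rightarrow\Spec\cR_v^{(q)}$ is \'etale in codimension one. So this holds if and only if $(\Spec\cR_v,\{\tau=0\})$ is plt, that is, if and only if $\{\tau=0\}$ is normal and klt. The volume form is obtained from b) by taking a residue. Finally, klt singularities are rational and Cohen--Macaulay.
\end{proof}

From now on we fix a nontrivial special test configuration $\bX$ of $X$, with valuation $v$. We write
\begin{align*}
A=A(v)\ ,\qquad S=S(v)\ ,\qquad B=\gr_vR_X\ .
\end{align*}
A base change replaces $v$ by a positive integral multiple and does not change $X_0$. All weights of $B$ are nonnegative, and the weight zero occurs in every large degree.

\subsection{Vector fields of negative degree}
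\begin{lemma}\label{fields}
Let $\theta\ne0$ be a bihomogeneous derivation of $B$ of degree $-e<0$.

\emph{a)} We have $e<\iota$.

\emph{b)} If $\bX$ is optimal and $\delta(X)<1$, then the weight of $\theta$ is nonnegative.
\end{lemma}
\begin{proof}
Since its degree is negative, $\theta$ is locally nilpotent. For $b\neq0$ let $\deg_\theta b$ be the largest $i$ with $\theta^ib\ne0$. Choose a bihomogeneous $b_1$ with $\deg_\theta b_1=1$ and put $y=b_1/\theta b_1$. Inverting the nonzero bihomogeneous elements of $\ker\theta$ gives a ring $K[z_1^{\pm1},\dots,z_p^{\pm1}]$. Here $K$ is a field of bidegree zero, and the $z_i$ have independent bidegrees. By Taylor's formula the corresponding localization of $B$ is $K[z^{\pm1}][y]$, with $\theta=\dl/\dl y$.

Let $\Omega_B$ be the volume form of Lemma \ref{rees} c). Its Lie derivative along $\theta$ is $\Omega_B$ times a regular function of negative degree, and so vanishes. Since $\Omega_B$ is also bihomogeneous,
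\begin{align*}
\Omega_B=z^\gamma y\cdot\eta\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_p}{z_p}\wedge\frac{dy}{y}
\end{align*}
for a top form $\eta$ of $K$. The monomial $z^\gamma y$ has degree $\iota$ and weight $A$.

Given rational numbers $\alpha,\beta$, let $\nu$ be the valuation which is trivial on $K$, monomial in $z,y$, and satisfies
\begin{align*}
\nu(b)=\alpha\deg b+\beta\wt b-\deg_\theta b
\end{align*}
for bihomogeneous $b$. The logarithmic order of $\Omega_B$ along $\nu$ is
\begin{align}\label{logorder}
\nu(z^\gamma y)=\alpha\iota+\beta A-1\ .
\end{align}

a) Take $(\alpha,\beta)=(1/e,0)$. Then $\nu\ge0$ on $B$. It is nontrivial, since $\ker\theta$ has transcendence degree $n\ge1$. As $\Spec B$ is klt, the log discrepancy $\iota/e-1$ is positive.

b) Suppose that the weight of $\theta$ is at most $-1$, and take $(\alpha,\beta)=(0,1)$. Then $\nu\ge0$ on $B$, and $\nu$ vanishes on the elements of weight zero. So on homogeneous elements $\nu$ is evaluation of sections by a valuation $u$ on $X_0$. By (\ref{volform}) and (\ref{logorder}), $A(u)=A-1$.

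The kernel of $\theta^i$ has codimension at most $\dim B_{\ell-ie}$ in $B_\ell$. Summing over $i\ge1$, the mean jumping number of $\deg_\theta$ on $B_\ell$ is at most $\ell/(e(n+1))+o(\ell)$. Therefore $S(u)\ge S-1/(e(n+1))$. Put $\delta=\delta(X)=\delta(X_0)$. Then
\begin{align*}
A-1\ \ge\ \delta\iota S(u)\ \ge\ A-\frac{\delta\iota}{e(n+1)}\ .
\end{align*}
This is impossible, because $\delta<1$ and $\iota\le n+1$.
\end{proof}

\subsection{Admissible weights}
Write $R=R_Y$. By Kodaira vanishing $R_X=R/(f_1,\dots,f_r)$, and the $f_j$ form a regular sequence.

Fix bihomogeneous generators $b_1,\dots,b_N$ of $B$ of positive degree, with weights $v_1,\dots,v_N$. Fix also finitely many bihomogeneous polynomials $g$ which generate the ideal of relations among them, and let $\mu_g$ be the weight of $g$. A \emph{lift} is a tuple $y=(y_1,\dots,y_N)$ of homogeneous elements of $R$ such that $y_i|_X$ has initial form $b_i$. The $f_j$ and the $y_i$ generate $R$. For $T\in\mathbb R_{>0}^r$ we give the monomial $f^ay^u$ the weight
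\begin{align*}
\textstyle\sum_ja_jT_j+\sum_iu_iv_i\ .
\end{align*}

\begin{definition}\label{adm}
$T$ is \textbf{admissible} if there is a lift $y$ such that each $g(y)$ is a linear combination of monomials $f^ay^u$ of the same degree, each of which has weight $>\mu_g$, or has weight $\mu_g$ and $a\neq0$.
\end{definition}

The restriction $g(y)|_X$ has valuation greater than $\mu_g$. So modulo $(f_1,\dots,f_r)$, the element $g(y)$ is a combination of monomials $y^u$ of weight $>\mu_g$. It follows that \emph{$T$ is admissible when all $T_j$ are large}.

Given $T$ and $y$ as in Definition \ref{adm}, let $\mathcal F^\mu\subset R$ be the span of the monomials of weight at least $\mu$. This is a multiplicative filtration. Let $Q$ be its associated graded ring, and let $\bar f_j,\bar y_i\in Q$ be the classes of $f_j,y_i$ in the weights $T_j,v_i$.

\begin{lemma}\label{flat}
Let $T$ be admissible and integral. Then $\mathcal F$ is the filtration of a valuation $w$ on $Y$, and $\bY=\Proj\cR_w$ is special. The $\bar f_j$ form a regular sequence in $Q$ with quotient $B$, and the quotient of $Q$ by any subset of them is a normal domain. With $\bff_j=\tau^{-T_j}f_j$ we have $\cR_w/(\bff_1,\dots,\bff_r)=\cR_v$. Finally,
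\begin{align}\label{AS}
A(w)=A+\sum_jT_j\ ,\qquad (m+1)S(w)=(n+1)S+\sum_j\frac{T_j}{d_j}\ .
\end{align}
\end{lemma}
\begin{proof}
Let $I=(\bar f_1,\dots,\bar f_r)$. By admissibility $g(\bar y)\in I$, so $Q/I$ is a quotient of $B$. Choose a set $\mathcal U$ of exponents such that the $b^u$, $u\in\mathcal U$, form a basis of $B$. Then the $\bar f^a\bar y^u$ with $u\in\mathcal U$ span $Q$. Their number in degree $\ell$ is
\begin{align*}
\sum_a\dim(R_X)_{\ell-a\cdot d}=\dim R_\ell=\dim Q_\ell\ .
\end{align*}
So they are a basis. Thus $Q$ is free over the polynomial ring $\C[\bar f]$, and $Q/I=B$.

By Lemma \ref{rees}, $B$ is Gorenstein with rational singularities. These properties are stable under deformation \cite{Elk}. So the quotient of $Q$ by any subset of the $\bar f_j$ has them near the vertex, and hence everywhere. In particular it is a normal domain.

Since $Q$ is a domain, $\mathcal F$ comes from a valuation on $R$. This valuation is nonnegative and takes the value zero in every large degree. It is therefore evaluation of sections by a valuation $w$ on $Y$. By Lemma \ref{rees} c), $\bY$ is special. The basis just constructed shows that $\cR_w/(\bff)=\cR_v$.

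Along the smooth locus of $\Spec\cR_v$, the Poincar\'e residue of
\begin{align*}
\frac{\tau^{-A(w)}\Omega_Y\wedge d\tau}{\bff_1\cdots\bff_r}
\end{align*}
is nowhere zero. It is a constant multiple of $\tau^{\sum T_j-A(w)}\Omega_X\wedge d\tau$. Lemma \ref{rees} b) now gives the formula for $A(w)$.

Let $\phi_Y(q)=\sum W(\ell)q^\ell\big/\sum h^0(Y,\ell H)q^\ell$ for the valuation $w$, and define $\phi_X$ in the same way for $v$. From the basis,
\begin{align*}
\phi_Y(q)=\phi_X(q)+\sum_j\frac{T_jq^{d_j}}{1-q^{d_j}}\ .
\end{align*}
Multiplying by $1-q$ and letting $q\uparrow1$ gives the formula for $S(w)$.
\end{proof}

The next lemma tells us when a weight can be lowered.

\begin{lemma}\label{lower}
In the situation of Lemma \ref{flat}, suppose that $Q$ has a derivation $\dl$ with $\dl\bar f_j=1$ and $\dl\bar f_i=0$ for $i\neq j$. Then $T$ remains admissible when $T_j$ is slightly decreased.
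\end{lemma}
\begin{proof}
We may replace $\dl$ by its component of degree $-d_j$ and weight $-T_j$. Then
\begin{align*}
\rho=\sum_{p\ge0}\frac{(-\bar f_j)^p}{p!}\,\dl^p
\end{align*}
is a bigraded ring endomorphism of $Q$. It is the identity modulo $\bar f_j$, it sends $\bar f_j$ to zero, and it fixes the other $\bar f_i$. Choose homogeneous $y_i'\in\mathcal F^{v_i}$ with class $\rho(\bar y_i)$. Then $y'$ is a lift. It defines the same filtration $\mathcal F$, because the $\bar f_i$ and the $\rho(\bar y_i)$ generate $Q$.

Each $g(\bar y)$ is a combination of monomials $\bar f^a\bar y^u$ of weight $\mu_g$ with $a\ne0$. Apply $\rho$. We find that $g(y')$ is a combination of monomials in $f,y'$ of two kinds: those of weight $\mu_g$ with $a\ne0$ and $a_j=0$, and those of weight $>\mu_g$. Both conditions survive a small decrease of $T_j$.
\end{proof}

\section{Logarithmic forms}
\subsection{Proof of Theorem \ref{extension}}
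Define
\begin{align*}
T_j^*=A\cdot\max\Big\{1,\frac{d_j}{\iota}\Big\}\ .
\end{align*}
We assume (1)--(3) together with the following alternative.
\begin{center}
$(*)$\quad \emph{Either} (4) \emph{holds, or $\bX$ is optimal and $\delta(X)<1$.}
\end{center}
The second case is needed only for Theorem \ref{half}.

\begin{proposition}\label{slice}\emph{(The central fiber splits off a line)}
Assume $(*)$. Let $T$ be admissible, with $T_i\in d_i\mathbb Z$ for all $i$. If $T_j>T_j^*$, then $Q$ has a derivation $\dl$ with $\dl\bar f_j=1$ and $\dl\bar f_i=0$ for $i\ne j$.
\end{proposition}

We postpone the proof to the next subsection and draw the consequence first.

\begin{proposition}\label{star}
Assume $(*)$. Then $T^*$ is admissible.
\end{proposition}
\begin{proof}
Start with a rational admissible $T$ such that $T_i\ge T_i^*$ for all $i$. It suffices to show that any one coordinate $T_j$ can be replaced by $T_j^*$. Keep the others fixed, and let $t$ be the infimum of the admissible values of $T_j$ in $[T_j^*,\infty)$.

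Admissibility depends only on which of the inequalities
\begin{align*}
\textstyle\sum a_iT_i+\sum u_iv_i\ge\mu_g\qquad(a\neq0,\ \deg f^ay^u=\deg g)
\end{align*}
are satisfied. There are finitely many of them, and each is either independent of $T_j$ or says that $T_j$ is at least some rational number. Hence $t$ is rational and the infimum is attained.

Suppose $t>T_j^*$. Admissibility is unchanged when $v$ and $T$ are multiplied by the same positive integer, so we may apply Proposition \ref{slice} with $T_j=t$. Then Lemma \ref{lower} contradicts the choice of $t$.
\end{proof}

Now assume (4). After a base change $\iota$ divides $A$, so that $T_j^*=d_jA/\iota$ is an integer. Lemma \ref{flat} provides a special test configuration $\bY$ in which $\bX$ is cut out by the $\bff_j$. By (\ref{AS}),
\begin{align}\label{final}
A(w)=\frac{kA}{\iota}\ ,\qquad (m+1)S(w)=(n+1)S+\frac{rA}{\iota}\ .
\end{align}
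Since $m+1-r=n+1$,
\begin{align*}
A(w)-kS(w)=\frac{k(n+1)}{\iota(m+1)}\,(A-\iota S)\ .
\end{align*}
In view of (\ref{beta}) this is (\ref{futaki}). $\Box$

\subsection{The obstruction class}
Let $U$ be smooth and let $E\subset U$ be a simple normal crossing divisor. Call a blow up \emph{elementary} if its center is smooth of codimension two, lies in one or two components of $E$, and is disjoint from the others. The reduced preimage of $E$ again has simple normal crossings.

\begin{lemma}\label{blow}
Let $\pi:(\tilde U,\tilde E)\rightarrow(U,E)$ be a composition of elementary blow ups. Let $\Theta$ be a $\mathbb Q$-divisor supported on $E$ with coefficients in $[0,1)$. Then for all $p$,
\begin{align*}
R\pi_*\big(\Omega^p_{\tilde U}(\log\tilde E)(\lfloor\pi^*\Theta\rfloor)\big)=\Omega^p_U(\log E)\ .
\end{align*}
\end{lemma}
\begin{proof}
By the projection formula and induction, passing at each step to the fractional part of the pull back of $\Theta$, it suffices to treat one blow up. Let $P$ be the exceptional divisor, and let the center be $\{x_1=x_2=0\}$ in local coordinates.

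If $E=\{x_1x_2=0\}$, then $\Omega^1(\log\tilde E)=\pi^*\Omega^1(\log E)$, and $\lfloor\pi^*\Theta\rfloor$ is $0$ or $P$. If $E=\{x_1=0\}$, then $\lfloor\pi^*\Theta\rfloor=0$ and
\begin{align*}
\Omega^1(\log\tilde E)=\cO\,\frac{dx_1}{x_1}\oplus\cO(P)\,dx_2\oplus\bigoplus_{i\ge3}\cO\,dx_i\ .
\end{align*}
In both cases the standard frame of $\Omega^p(\log E)$ exhibits our sheaf as a sum of copies of $\cO$ and $\cO(P)$. Now use $R\pi_*\cO=R\pi_*\cO(P)=\cO$.
\end{proof}

We turn to the proof of Proposition \ref{slice}. Let $\bD_i=\{\bff_i=0\}\subset\bY$, let $\bD=\sum\bD_i$, and put $E=\bD+Y_0$. Let $U\subset\bY$ be the largest open set on which $\bY$ is smooth over $\mathbb A^1$ and $E$ has simple normal crossings. It is invariant under the $\C^*$ action, and it contains
\begin{align*}
U^*=\{\tau\ne0\}=Y\times\C^*\ .
\end{align*}
The fiber $Y_0$ is normal, and the $\bar f_i$ generate distinct prime ideals of $Q$. Hence the complement of $U_0=U\cap Y_0$ has codimension at least two in $Y_0$.

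\medskip
\noindent\textbf{Step 1}: \emph{The class.}

Let $\mathcal A$ be the sheaf on $U$ of $\C[\tau]$-linear derivations of $\bigoplus_{\ell\in\mathbb Z}\bH^\ell$ which have degree $-d_j$ and preserve the ideals $(\bff_i)$, $i\ne j$. Choose a local generator $s$ of $\bH$ and write $\bff_j=xs^{d_j}$. A section of $\mathcal A$ has the form
\begin{align*}
\dl=s^{-d_j}\Big(V+a\,s\frac{\dl}{\dl s}\Big)\ ,\qquad\text{with}\quad \dl\bff_j=V(x)+d_jax\ .
\end{align*}
Here $a$ is a function and $V$ is a relative vector field tangent to the $\bD_i$, $i\neq j$. Because the crossings are normal, $\dl\mapsto\dl\bff_j$ is surjective. An element of its kernel is determined by $V$, which may be any such field that is also tangent to $\bD_j$. This gives an exact sequence of vector bundles
\begin{align}\label{seq}
0\ra\cT\ra\mathcal A\ra\cO_U\ra0\ ,\qquad \cT=T_{U/\mathbb A^1}(-\log\bD)\otimes\bH^{-d_j}\ .
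\end{align}
Let $\mathbf c\in H^1(U,\cT)$ be its class. This group is a $\C[\tau]$-module graded by weight, and $\mathbf c$ has weight $-T_j$.

The same construction on $Y$, with $f_j$ in place of $\bff_j$, gives a class
\begin{align*}
c_Y\in H^1\big(Y,T_Y(-\log D)\otimes H^{-d_j}\big)\ .
\end{align*}
We also write $c_Y$ for its pull back to $U^*$. Since $\bff_j=\tau^{-T_j}f_j$,
\begin{align}\label{generic}
\mathbf c|_{U^*}=\tau^{T_j}c_Y\ .
\end{align}

By Lemma \ref{rees} a) and the normality of $Q$, a section of $\mathcal A|_{U_0}$ is a derivation of $Q$ of degree $-d_j$ which preserves $(\bar f_i)$ for $i\ne j$. For reasons of degree it annihilates these $\bar f_i$. So we must prove that $\mathbf c|_{U_0}=0$.

\medskip
\noindent\textbf{Step 2}: \emph{Pulling back.}

Put $\epsilon=\max\{0,1-\iota/d_j\}\in[0,1)$ and $p=\epsilon T_j$, an integer. We claim that
\begin{align}\label{extends}
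\tau^{A+p}c_Y\ \text{ is the restriction to $U^*$ of a class }\ \mathbf h\in H^1(U,\cT)\ .
\end{align}

The rational map $U\dashrightarrow Y$ given by the projection of $U^*$ is undefined only on a subset of $U_0$ of codimension at least two in $U$. Localize at the generic points of its components of codimension two. Over these two dimensional regular local rings, the map is resolved by successive blow ups of closed points. So, after removing from $U$ a closed subset of $U_0$ of codimension at least three in $U$, we obtain a composition $\pi$ of elementary blow ups, with centers over $U_0$, and a morphism $\varphi$:
\begin{align*}
(U,E)\ \overset{\pi}{\longleftarrow}\ (\tilde U,\tilde E)\ \overset{\varphi}{\ra}\ (Y,D)\ .
\end{align*}
The removal does not affect the first cohomology of a vector bundle on the smooth variety $U$, and we ignore it in this step.

Let $\omega$ be the nowhere vanishing section of $\Omega^m_Y(\log D)\otimes H^{\iota}$ which corresponds to $\Omega_Y/(f_1\cdots f_r)$. Contraction with $\omega$ turns $c_Y$ into a class in
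\begin{align*}
H^1\big(Y,\Omega_Y^{m-1}(\log D)\otimes H^{\iota-d_j}\big)\ .
\end{align*}
Since $\varphi^{-1}(D)\subset\tilde E$, logarithmic forms pull back to logarithmic forms. Pull back by $\varphi$ and multiply by $d\tau/\tau$. This gives a class in
\begin{align}\label{up}
H^1\big(\tilde U,\Omega^m_{\tilde U}(\log\tilde E)\otimes\varphi^*H^{\iota-d_j}\big)\ .
\end{align}

The identification of $H$ with $\bH$ on $U^*$ extends to $\varphi^*H=\pi^*\bH(-Z)$, for a divisor $Z$ supported over $U_0$. It is effective, because $R\subset\cR_w$ and a power of $H$ is globally generated. Computing the divisor of $f_j$ in two ways,
\begin{align*}
d_jZ+\varphi^*D_j=\pi^*(\bD_j+T_jY_0)\ .
\end{align*}
It follows that
\begin{align*}
(d_j-\iota)Z\le\pi^*(\epsilon\bD_j)+p\,\pi^*Y_0\ .
\end{align*}
For $\iota\ge d_j$ this uses $Z\ge0$, and for $\iota<d_j$ it uses $\varphi^*D_j\ge0$. The left side is integral, so
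\begin{align*}
\varphi^*H^{\iota-d_j}\subset\tau^{-p}\,\pi^*\bH^{\iota-d_j}\big(\lfloor\pi^*(\epsilon\bD_j)\rfloor\big)\ .
\end{align*}
By Lemma \ref{blow} with $\Theta=\epsilon\bD_j$, our class in (\ref{up}) yields a class in
\begin{align}\label{down}
H^1\big(U,\tau^{-p}\,\Omega^m_U(\log E)\otimes\bH^{\iota-d_j}\big)\ .
\end{align}

By Lemma \ref{rees} b) and (\ref{AS}), the form $\tau^{-A}\omega\wedge d\tau/\tau$ generates $\Omega_U^{m+1}(\log E)\otimes\bH^\iota$. Hence contraction with $\omega\wedge d\tau/\tau$ identifies the sheaf in (\ref{down}) with
\begin{align*}
\tau^{-A-p}\,T_U(-\log E)\otimes\bH^{-d_j}\ .
\end{align*}
Under this identification our class restricts to $c_Y$ on $U^*$. Finally, the generator $\xi$ of the $\C^*$ action gives a splitting
\begin{align*}
T_U(-\log E)=T_{U/\mathbb A^1}(-\log\bD)\oplus\cO_U\,\xi\ .
\end{align*}
Projecting to the first summand proves (\ref{extends}). Passing to a homogeneous component, we may assume that $\mathbf h$ has weight $-A-p$.

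\medskip
\noindent\textbf{Step 3}: \emph{There is no torsion.}

The hypothesis $T_j>T_j^*$ says precisely that the integer
\begin{align*}
q=T_j-p-A=\min\{1,\iota/d_j\}\,T_j-A
\end{align*}
is positive. By (\ref{generic}) and (\ref{extends}), the class $\mathbf z=\mathbf c-\tau^q\mathbf h$ has weight $-T_j$ and vanishes on $U^*$. Since $H^1(U^*,\cT)=H^1(U,\cT)[\tau^{-1}]$, it is annihilated by a power of $\tau$.

Suppose $\mathbf z\ne0$, and take $l\ge0$ with $\tau^l\mathbf z\ne0=\tau^{l+1}\mathbf z$. The sequence
\begin{align*}
H^0(U_0,\cT|_{U_0})\ra H^1(U,\cT)\overset{\tau}{\ra}H^1(U,\cT)
\end{align*}
is exact. So $\cT|_{U_0}$ has a nonzero section of weight $-T_j-l-1$. This is a derivation $\dl'\ne0$ of $Q$, of degree $-d_j$ and of negative weight, which annihilates all the $\bar f_i$.

Let $I=(\bar f_1,\dots,\bar f_r)$, and let $t\ge0$ be maximal with $\dl'Q\subset I^t$. Then $\dl'I\subset I^{t+1}$, so $\dl'$ induces a nonzero derivation
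\begin{align*}
B=Q/I\ra I^t/I^{t+1}=\bigoplus_{|a|=t}B\,\bar f^a\ .
\end{align*}
A nonzero component of it is a bihomogeneous derivation of $B$ of degree at most $-d_j$ and of negative weight. If (4) holds, this contradicts Lemma \ref{fields} a). In the other case of $(*)$ it contradicts Lemma \ref{fields} b).

Therefore $\mathbf c=\tau^q\mathbf h$ with $q>0$, and $\mathbf c|_{U_0}=0$. Proposition \ref{slice} is proved, and with it Theorem \ref{extension}. $\Box$

\subsection{Stability of $Y$ implies stability of $X$}
The first assertions of Corollary \ref{descent} follow from (\ref{futaki}) and criteria i) and ii). If $\delta(X)\le1$, apply the construction to an optimal $\bX$, so that $S=A/(\iota\,\delta(X))$. By (\ref{final}),
\begin{align*}
\frac{m+1}{\delta(Y)}\ \ge\ \frac{(m+1)kS(w)}{A(w)}\ =\ \frac{n+1}{\delta(X)}+r\ .
\end{align*}
This is (\ref{delta}). $\Box$

\medskip
For the remaining corollaries we record what happens when $F_1$ vanishes.

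\begin{lemma}\label{limit}
Assume \emph{(1)--(4)}, and let $Y$ be K\"ahler Einstein. If $F_1(\bX)=0$, there is a one parameter subgroup $\lambda$ of $\Gamma$ such that the limits $\bar f_j=\lim_{t\rightarrow0}\lambda(t)f_j$ exist in $H^0(Y,d_jH)$ and cut out a subscheme isomorphic to $X_0$.
\end{lemma}
\begin{proof}
By (\ref{futaki}), $F_1(\bY)=0$, so $\bY$ is a product. This means that the filtration of $w$ is split by a second grading of the ring $R$, which identifies $R$ with $Q$. In this grading $\bar f_j$ is the component of $f_j$ of lowest weight, and that weight is $d_jA/\iota$. By Lemma \ref{rees} c) and (\ref{final}), $\Omega_Y$ has weight $kA/\iota$.

Subtract $A/\iota$ times the degree from all weights. The resulting one parameter subgroup fixes $\Omega_Y$, and so lies in $\Gamma$. It fixes each $\bar f_j$ and contracts the other components of $f_j$ to zero.
\end{proof}

Under the hypotheses of Corollary \ref{poly}, $X$ is K-semistable. If it is not K-polystable, criterion iv) gives a nontrivial $\bX$ with $F_1=0$ and K-polystable central fiber. Since the orbit of $(f_1,\dots,f_r)$ is closed, Lemma \ref{limit} gives $X_0\cong X$. This contradiction proves Corollary \ref{poly}. $\Box$

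\medskip
Next let $Y$ be rational homogeneous. It is K\"ahler Einstein, so the first assertion of Corollary \ref{homog} follows from Corollary \ref{descent}. Moreover $H$ is very ample and the identity component of $\Gamma$ is semisimple.

Embed $Y\times\PP^{r-1}$ by $H^d\boxtimes\cO(1)$. A tuple $(f_1,\dots,f_r)$ cuts out a smooth complete intersection if and only if the hyperplane section $\sum t_jf_j=0$ is smooth. We check that the dual variety is a hypersurface. If it had defect $e>0$, then by Ein's theorem \cite{Ein} the product would contain a line of anticanonical degree
\begin{align*}
\tfrac12\big((m+r-1)+e+2\big)=r+\tfrac12(n+e+1)>r+1\ .
\end{align*}
But a line lies in one of the factors. In $\PP^{r-1}$ it has anticanonical degree $r$. If it lies in $Y$, then $d=\iota=1$ and its anticanonical degree is $k=r+1$.

So the tuples which do not give smooth complete intersections are the zeros of a single polynomial. This polynomial is invariant under the semisimple identity component of $\Gamma$. If $X$ is not K-stable, there is a nontrivial $\bX$ with $F_1=0$. By Lemma \ref{limit} and invariance, $X_0$ is a smooth complete intersection of the same type. It has a nontrivial $\C^*$ action. This proves Corollary \ref{homog}. $\Box$

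\medskip
It remains to prove Theorem \ref{half}. The Picard group of $Y$ has no torsion, so (1)--(3) hold with $r=1$ for a suitable $H$. We may assume $\delta(X)<1$.

\smallskip
\noindent\textbf{Case 1}: $\iota\le d_1$. By (\ref{delta}), $\delta(Y)<\frac{m+1}{m}\,\delta(X)<2\delta(X)$.

\smallskip
\noindent\textbf{Case 2}: $\iota>d_1$. Take $\bX$ optimal. By Proposition \ref{star}, $T_1=A$ is admissible. Then (\ref{AS}) gives $A(w)=2A$ and $(m+1)S(w)>mS$. Hence
\begin{align*}
\delta(Y)\le\frac{A(w)}{kS(w)}<2\,\frac{(m+1)\iota}{mk}\,\delta(X)\le2\delta(X)\ .
\end{align*}
The last step uses $\iota\le k-1$ and $k\le m+1$. Theorem \ref{half} follows. $\Box$

\end{document}
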